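\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\dbar}{\overline{d}}
\newcommand{\TC}{\mathrm{TC}}

\begin{document}
\subjclass[2020]{Primary 37A35, 37A40; secondary 37A15, 60G10, 60G55}

\title[Complements of the Poisson-Pinsker factor]{Complements of the Poisson-Pinsker factor and Pinsker's conjecture for amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countably infinite amenable group and $Y$ a free ergodic infinite measure preserving action with a dissipative Cartesian power. For an extension $X$ of $Y$, we prove that the Poisson suspension of $Y$ has an independent complement in that of $X$ if and only if the extension is Bernoulli. We then show that every free ergodic action of zero Poisson entropy is the Poisson-Pinsker factor of an action whose suspension is not even a factor of the product of a zero entropy system and a system of completely positive entropy. Thus Pinsker's conjecture fails for every $G$, already for mixing infinitely divisible processes. It also fails over every free ergodic probability preserving action of zero entropy.
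\end{abstract}

\keywords{Poisson suspensions, Pinsker factor, Bernoulli extensions, amenable groups}

\maketitle

\section{Introduction}

Pinsker conjectured in \cite{Pin} that an ergodic automorphism is always the direct product of a zero entropy system and a system of completely positive entropy (cpe). Ornstein gave counterexamples \cite{OrnPin}, and Austin \cite{Aus} proved the weak form of the conjecture, where zero entropy is replaced by small entropy, for free ergodic actions of countable amenable groups. For Gaussian automorphisms the original statement is true, with a Bernoulli second factor: it suffices to split the spectral measure into its singular and absolutely continuous parts (see \cite{dlR}).

The other half of the theory of infinitely divisible processes is the theory of Poisson suspensions. Extending results of \cite{JMRR}, Roy \cite{RoyPin} identified their Pinsker factor: if $X$ is an ergodic infinite measure preserving action of a countable amenable group, then either its suspension $X^{*}$ is cpe, or the Pinsker factor of $X^{*}$ is the suspension $Y^{*}$ of a factor $Y$ of $X$, called the \emph{Poisson-Pinsker factor}. This leaves the question of whether $Y^{*}$ splits off, as it does in the Gaussian case. Product decompositions of suspensions were studied in \cite{RoyInf} under a spectral hypothesis on the base.

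We first give an exact criterion (Theorem \ref{thm:criterion} and Corollary \ref{cor:criterion}). If $Y$ is free and one of its Cartesian powers is dissipative, then $Y^{*}$ splits off if and only if $X$ is a Bernoulli extension of $Y$, and a Bernoulli complement can then be found. When $Y\times Y$ is dissipative, the extension $X^{*}\to Y^{*}$ even determines $X\to Y$, up to multiplication by a Bernoulli shift (Theorem \ref{thm:stable}).

We then drop the dissipativity and prove that the conjecture fails over every free Pinsker factor. Each free ergodic $Y$ of zero Poisson entropy is the Poisson-Pinsker factor of some $X$ such that $X^{*}$ is not a factor of any product of a zero entropy system and a cpe system (Theorem \ref{thm:poisson}). Every countably infinite amenable group therefore has a mixing infinitely divisible counterexample (Corollary \ref{cor:ID}). Likewise, each free ergodic probability preserving action of zero entropy is the Pinsker factor of such a counterexample, which moreover has no cpe factors other than factors of Bernoulli shifts (Theorem \ref{thm:finite}). We know of no earlier published counterexample among Poisson suspensions, nor of one valid for all amenable groups.

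The criterion is obtained by following one particle of the suspension, a device also used in \cite{Mey}, and by applying Thouvenot's relative theory \cite{Tho1,Tho2}. The examples are co-induced from a non-Bernoulli $K$-process as in \cite{DGRS}, with a subrelation of the orbit relation in place of a subgroup. The transfer of relative properties through orbit equivalence goes back to \cite{RW} and \cite{DP}.

\section{Background on Poisson suspensions and Bernoulli extensions}

Throughout, $G$ is a countably infinite amenable group with identity $e$, and $(F_{m})$ is a left F\o lner sequence. Maps are measurable and null sets are ignored.

\subsection{Systems and extensions}\label{sub:systems}

A \emph{system} is a measure preserving action $x\mapsto gx$ of $G$ on a standard $\sigma$-finite space. The systems called $X$ and $Y$ always have continuous measures. An \emph{extension} $\pi:(X,\mu)\to(Y,\nu)$ is an equivariant map sending $\mu$ to $\nu$, so that $\mu=\int\mu_{y}\,d\nu(y)$ with probabilities $\mu_{y}$. If these are probability systems, a \emph{complement} of $Y$ in $X$ is a probability system $K$ such that $X\simeq Y\times K$ over $Y$. We denote by $B$ the Bernoulli shift $[0,1]^{G}$, with $(hb)(g)=b(gh)$. One-point systems count as Bernoulli shifts.

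Let $Y$ be free and ergodic and let $0<\nu(A)<\infty$. By \cite{CFW}, there is an ergodic automorphism $R$ of $A$ whose orbits are the sets $Gy\cap A$. If $Y$ is a probability system, there are consequently partitions $\mathcal{C}_{n}(y)$ of $G$ into finite sets, with $\mathcal{C}_{n}(hy)=\mathcal{C}_{n}(y)h^{-1}$, whose pieces containing $e$ increase to $G$.

\subsection{Poisson suspensions}

If $\nu$ is infinite, the suspension $(Y^{*},\nu^{*})$ is the Poisson process of intensity $\nu$, viewed as a random countable set $\omega\subset Y$, with the action $\omega\mapsto g\omega$. We use two classical facts (see \cite{LP}). First, an extension $X\to Y$ yields an extension $X^{*}\to Y^{*}$, whose conditional measure $\mu_{\omega}^{*}$ is obtained by lifting the points $y\in\omega$ independently, with laws $\mu_{y}$. Second, Mecke's formula
\[
\int\sum_{y\in\omega}\varphi(y,\omega)\,d\nu^{*}(\omega)=\iint\varphi(y,\omega\cup\{y\})\,d\nu(y)\,d\nu^{*}(\omega)\qquad(\varphi\geq0)
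\]
shows that a property of almost every configuration is shared by $\omega\cup\{y\}$ for almost every $(y,\omega)$. If $Y$ is free, it also shows that $\omega\cap g\omega=\emptyset$ for $g\neq e$, so $Y^{*}$ is free.

The suspension of an ergodic infinite system is ergodic. It is mixing if $Y$ is of \emph{zero type}, meaning that $\nu(A\cap gA')\to0$ as $g\to\infty$ for sets of finite measure (see \cite{RoyInf,Dan}).

\subsection{Entropy}\label{sub:entropy}

We need two results of \cite{GTW} on ergodic probability systems. The Pinsker factor of a direct product is the product of the Pinsker factors. In a joining of a system $U$ with a zero entropy system, the two are conditionally independent given the Pinsker factor of $U$.

For finite-valued random variables, we write
\[
\TC(\Xi_{1},\dots,\Xi_{k}\mid\Theta)=\sum_{i}H(\Xi_{i}\mid\Theta)-H(\Xi_{1},\dots,\Xi_{k}\mid\Theta).
\]
This \emph{total correlation} is the mean Kullback-Leibler divergence of the conditional law from the product of its marginals. It does not increase when variables are grouped, or replaced by functions of themselves.

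\subsection{Factors of Bernoulli shifts}

Let $L$ be a finite alphabet. For a finite set $F$, let $\dbar_{F}$ be the transportation distance between laws on $L^{F}$, for the normalized Hamming metric. For two jointly defined random probability measures on $L^{G}$, put
\[
\dbar(\alpha,\alpha')=\limsup_{m}\mathbb{E}\,\dbar_{F_{m}}(\alpha,\alpha').
\]
On invariant measures this is Ornstein's distance. By \cite{OW}, a $\dbar$-limit of factors of $B$ is a factor of $B$, and a probability system is a factor of $B$ as soon as all its finite-valued processes are. For $G=\mathbb{Z}$, factors of $B$ are Bernoulli.

If $\mathcal{C}$ is a partition of $G$, let $\alpha^{\mathcal{C}}$ be the product of the marginals of $\alpha$ on the pieces of $\mathcal{C}$. Then $(\alpha^{\mathcal{C}})^{\mathcal{C}'}=\alpha^{\mathcal{C}\vee\mathcal{C}'}$. Applying the same operation to a coupling gives the first of the following inequalities, which implies the second:
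\begin{equation}\label{eq:cut}
\dbar(\alpha^{\mathcal{C}},\lambda^{\mathcal{C}})\leq\dbar(\alpha,\lambda),\qquad\dbar(\lambda,\lambda^{\mathcal{C}})\leq2\,\dbar(\lambda,\alpha)\ \text{ if }\alpha=\alpha^{\mathcal{C}}.
\end{equation}
Both hold for $\dbar_{F}$ as well. The next statement is a form of Shields' almost block independence criterion \cite{Shi}.

\begin{prop}\label{pro:cut}
Let $\lambda$ be an invariant probability on $L^{G}$. Assume that for each $\varepsilon>0$ there is an invariant random partition $\mathcal{C}$ of $G$ into finite sets with $\dbar(\lambda,\lambda^{\mathcal{C}})\leq\varepsilon$. Then $\lambda$ is a factor of $B$.
\end{prop}

\begin{proof}
Apply Section \ref{sub:systems} to a copy of $B$ independent of $\mathcal{C}$. We get a partition $\mathcal{T}$ into finite sets such that, with probability at least $1-\varepsilon$, the $\mathcal{C}$-piece of $e$ lies in its $\mathcal{T}$-piece. Hence $\dbar(\lambda^{\mathcal{C}},\lambda^{\mathcal{C}\vee\mathcal{T}})\leq\varepsilon$. By (\ref{eq:cut}), $\dbar(\lambda^{\mathcal{C}\vee\mathcal{T}},\lambda^{\mathcal{T}})\leq\varepsilon$. So $\lambda$ is within $3\varepsilon$ of $\mathbb{E}\lambda^{\mathcal{T}}$. The latter is a factor of $B$, because it is obtained by filling the finite pieces of $\mathcal{T}$ independently.
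\end{proof}

\subsection{Bernoulli extensions}

Let $\pi:X\to Y$ be an extension with $Y$ free and ergodic, and take $A$ and $R$ as in Section \ref{sub:systems}. Write $Ry=\gamma(y)y$ and set $\widetilde{R}x=\gamma(\pi x)x$ on $\pi^{-1}A$. The extension is \emph{Bernoulli} if $\widetilde{R}$ is isomorphic, over $R$, to the product of $R$ and a Bernoulli automorphism. For $G=\mathbb{Z}$, one may take the induced maps for $R$ and $\widetilde{R}$.

We use Thouvenot's theory (\cite{Tho1,Tho2}; see also \cite{Rah,Kie,DP}) in the following form.

\medskip
\noindent(T) \emph{An extension of ergodic automorphisms is the product of its base and a Bernoulli automorphism, over the base, if and only if every finite partition is very weak Bernoulli relative to the base.}
\medskip

All we need to know about the last property is that it is determined by the distribution of the conditional law of the process given the base.

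A \emph{field} over a system $V$ is a family $(\lambda_{v})_{v\in V}$ of probabilities on a standard Borel $G$-space $E$, with $\lambda_{gv}=g\lambda_{v}$. It is also a field over any product $V\times V'$. A \emph{sampler over $V$} is an equivariant map $\chi:V\times B\to E$ such that $\chi(v,\cdot)$ has law $\lambda_{v}$ for almost every $v$.

\begin{prop}\label{pro:sampler}
The following are equivalent:
\begin{enumerate}
\item $X\to Y$ is Bernoulli;
\item $(\mu_{y})$ has a sampler over $Y$;
\item $(\mu_{y})$ has a sampler over $Y\times W$, for some mixing probability system $W$.
\end{enumerate}
In particular, (1) does not depend on $A$ and $R$. If $Y$ is a probability system, these conditions imply that $Y$ has a Bernoulli complement in $X$.
\end{prop}

\begin{proof}
Assume (1), and let $f$ be the zero coordinate of the Bernoulli automorphism. Under $\mu_{y}$, the variables $f(gx)$, for those $g$ with $gy\in A$, are independent, have a fixed law, and determine $x$. Sampling $f(gx)$ from $b(g)$ gives (2). If $A=Y$, the process $(f(gx))_{g\in G}$ is a Bernoulli complement. That (2) implies (3) is clear.

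Assume (3), with sampler $\chi$, and let $R_{W}(y,w)=(Ry,\gamma(y)w)$ on $A\times W$. The group elements taking $y$ to $R^{n}y$ are distinct, so they tend to infinity. As $W$ is mixing, an $R_{W}$-invariant function depends on $y$ only. Thus $R_{W}$ is ergodic.

Choose a retraction $\tau:Y\to A$ with $\tau(y)\in Gy$, and put $D(y)=\{g:\tau(gy)=y\}$ for $y\in A$. The nonempty sets $D(gy)g$, with $gy\in A$, partition $G$. By encoding $b|_{D(y)}$ in a single uniform variable, we see that the lift of $R_{W}$ to $A\times W\times B$ is the product of $R_{W}$ and a Bernoulli automorphism.

Let $P$ be a finite partition of $\pi^{-1}A$. By (T), $\chi^{-1}P$ is very weak Bernoulli relative to $A\times W$. Given $(y,w)$, its process has the law of the $(P,\widetilde{R})$-process under $\mu_{y}$. So $P$ is very weak Bernoulli relative to $A$. Finally $\widetilde{R}$ is ergodic, being a factor of the above product, and (T) gives (1).
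\end{proof}

\section{The main results}

In this section $Y$ is a free ergodic system of infinite measure, $X\to Y$ is an extension, and $\Omega=Y^{*}$. We say that $Y^{p}$ is \emph{dissipative} if it has a fundamental domain, that is, a set whose translates partition it. This holds for instance if $\sum_{g}\nu(A\cap gA)^{p}<\infty$ for one set $A$ of finite positive measure.

\begin{prop}\label{pro:noise}
The systems $(Y\times B)^{*}$ and $\Omega\times B$ are isomorphic over $\Omega$. If $(\mu_{y})$ has a sampler over $V\times Y$, then $(\mu_{\omega}^{*})$ has a sampler over $V\times\Omega$.
\end{prop}

\begin{proof}
Fix a measurable enumeration of the points of each configuration, and let $j(y,\omega)\in\mathbb{N}$ be the index of $y$ in $\omega$. Identify each $b(g)$ with a sequence $(b(g)_{j})_{j\in\mathbb{N}}$ of independent uniform variables. For $y\in\omega$, define $b_{y}\in B$ by
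\[
b_{y}(g)=b(g)_{j(gy,g\omega)}.
\]
Given $\omega$, the $b_{y}$ are independent, have the law of $b$, and determine $b$. When $(\omega,b)$ is replaced by $(h\omega,hb)$, the point $hy$ receives $hb_{y}$. This proves the first assertion. If $\chi$ is a sampler of $(\mu_{y})$ over $V\times Y$, then $(v,\omega,b)\mapsto\{\chi(v,y,b_{y}):y\in\omega\}$ is a sampler of $(\mu_{\omega}^{*})$.
\end{proof}

The next proposition is the key step. A complement suffices to produce the lift of one particle, and independent lifts of all the particles reproduce the complement. This allows a copy of $Y$ to be traded for two copies of $\Omega$.

\begin{prop}\label{pro:step}
Let $(K,\kappa)$ be a complement of $\Omega$ in $X^{*}$, and assume that the constant field $\kappa$ has a sampler over $V\times Y$. Then $(\mu_{y})$ has a sampler over $V\times\Omega\times Y$, and $\kappa$ has a sampler over $V\times\Omega\times\Omega$.
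\end{prop}

\begin{proof}
Let $\Phi:\Omega\times K\to X^{*}$ be an isomorphism over $\Omega$. For almost every $\omega$, the map $\Phi(\omega,\cdot)$ sends $\kappa$ to $\mu_{\omega}^{*}$, and $\Phi(g\omega,gu)=g\Phi(\omega,u)$ for all $g$ and almost all $u$. By Mecke's formula, the same is true at $\omega\cup\{y\}$ for almost every $(\omega,y)$. Let $\Psi(\omega,y,u)$ be the point of $\Phi(\omega\cup\{y\},u)$ that lies above $y$. Then $\Psi$ is equivariant and $\Psi(\omega,y,\cdot)$ sends $\kappa$ to $\mu_{y}$. If $\chi$ is the given sampler of $\kappa$, it follows that
\[
(v,\omega,y,b)\mapsto\Psi\bigl(\omega,y,\chi(v,y,b)\bigr)
\]
is a sampler of $(\mu_{y})$ over $(V\times\Omega)\times Y$.

Proposition \ref{pro:noise} now provides a sampler over $(V\times\Omega)\times\Omega$ whose value at $(v,\omega,\omega')$ has law $\mu_{\omega'}^{*}$. The $K$-coordinate of $\Phi^{-1}$ sends $\mu_{\omega'}^{*}$ to $\kappa$, so composing with it gives a sampler of $\kappa$.
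\end{proof}

\begin{thm}\label{thm:criterion}
Let $Y$ be a free ergodic system of infinite measure such that $Y^{p}$ is dissipative for some $p$. For any extension $X\to Y$, the following are equivalent:
\begin{enumerate}
\item $Y^{*}$ has a complement in $X^{*}$;
\item $Y^{*}$ has a Bernoulli complement in $X^{*}$;
\item the extension $X\to Y$ is Bernoulli.
\end{enumerate}
Moreover, every complement is a factor of a Bernoulli shift.
\end{thm}

\begin{proof}
If (3) holds, Propositions \ref{pro:sampler} and \ref{pro:noise} give a sampler of $(\mu_{\omega}^{*})$ over $\Omega$. Since $\Omega$ is a free ergodic probability system, Proposition \ref{pro:sampler} yields (2), hence (1).

Now let $(K,\kappa)$ be a complement, and let $\Delta$ be a fundamental domain of $Y^{p}$. Choose $\psi:[0,1]\to K$ with law $\kappa$. The formula
\[
\chi(gv,gb)=g\psi(b(e)),\qquad v\in\Delta,\ g\in G,
\]
defines a sampler of $\kappa$ over $Y^{p}$. After $p-1$ applications of Proposition \ref{pro:step}, $\kappa$ has a sampler over $\Omega^{2p-2}\times Y$. One more application gives samplers of $(\mu_{y})$ over $\Omega^{2p-1}\times Y$ and of $\kappa$ over $\Omega^{2p}$.

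As $L^{2}(Y^{p})$ is a multiple of the regular representation, $\nu(A\cap gA')^{p}\to0$ for sets of finite measure. Thus $Y$ is of zero type and $\Omega^{2p-1}$ is mixing. Proposition \ref{pro:sampler} gives (3).

Finally, let $\chi'$ be the sampler of $\kappa$ over $W=\Omega^{2p}$. Let $f$ be a finite-valued function on $K$, and let $\lambda$ be the law of its process. For $n$ large, $f(\chi'(w,b))$ agrees, with probability at least $1-\varepsilon$, with a function of $w$ and of the restriction of $b$ to the $\mathcal{C}_{n}(w)$-piece of $e$. Given $w$, the process of this function has independent restrictions to the pieces of $\mathcal{C}_{n}(w)$, while the process of $f\circ\chi'$ has law $\lambda$. By (\ref{eq:cut}), $\dbar(\lambda,\lambda^{\mathcal{C}_{n}})\leq2\varepsilon$. We conclude by Proposition \ref{pro:cut}.
\end{proof}

In a product of a zero entropy system and a cpe system, the first factor is the Pinsker factor. Together with Roy's theorem, this gives:

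\begin{cor}\label{cor:criterion}
Let $X$ be an ergodic infinite system whose Poisson-Pinsker factor $Y$ exists and satisfies the hypotheses of Theorem \ref{thm:criterion}. Then $X^{*}$ is the product of a zero entropy system and a cpe system if and only if it is the product of a zero entropy system and a Bernoulli shift, and this happens exactly when $X\to Y$ is Bernoulli.
\end{cor}

For $G=\mathbb{Z}$, the factor $Y$ is automatically free with continuous measure, and the hypothesis just says that some Cartesian power of $X$ is dissipative. Rank one transformations with dissipative square are constructed in \cite{AFS}, and they have zero Poisson entropy by \cite{JMRR}.

For $p=2$ we can compare two arbitrary extensions.

\begin{thm}\label{thm:stable}
Assume that $Y\times Y$ is dissipative, and let $X_{1}$ and $X_{2}$ be extensions of $Y$. Then $X_{1}^{*}\times B\simeq X_{2}^{*}\times B$ over $Y^{*}$ if and only if $X_{1}\times B\simeq X_{2}\times B$ over $Y$.
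\end{thm}

\begin{proof}
The proof of Proposition \ref{pro:noise} gives $(X_{i}\times B)^{*}\simeq X_{i}^{*}\times B$ over $X_{i}^{*}$, so the second condition implies the first.

Conversely, read an isomorphism over $Y^{*}$ at the configurations $\omega\cup\{y\}$. By Mecke's formula, this gives
\[
X_{1}\times X_{1}^{*}\times B\simeq X_{2}\times X_{2}^{*}\times B\quad\text{over }Y.
\]
It is therefore enough to prove that $Y\times X_{i}^{*}\times B\simeq Y\times B$ over $Y$, and to pull this isomorphism back to $X_{i}$. Let $\Delta$ be a fundamental domain of $Y\times X_{i}$, with sections $\Delta_{y}\subset X_{i}$. For fixed $y$, the pair $(\xi\cap\Delta_{y},b(e))$, where $\xi\in X_{i}^{*}$, has a continuous law. Encode it by a uniform variable $t(y,\xi,b)$. Since the sets $g^{-1}\Delta_{gy}$ partition $X_{i}$, the variables $t(gy,g\xi,gb)$, $g\in G$, are independent given $y$, and they determine $(\xi,b)$.
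\end{proof}

The dissipativity cannot simply be removed from Theorem \ref{thm:criterion}. Let $(K,U)$ be a non-Bernoulli $K$-automorphism and let $a$ be irrational. Let $(i,j)\in\mathbb{Z}^{2}$ act on $Y=\mathbb{Z}\times\mathbb{T}$ by $(n,\theta)\mapsto(n+j,\theta+ia)$, and on $K^{\mathbb{N}}$ by $U^{i}$ in each coordinate. By (T), the extension $X=Y\times K^{\mathbb{N}}$ is not Bernoulli. Given $\omega\in Y^{*}$, order the points on each occupied circle, starting after the longest gap, and group this circle with the empty ones that follow it. The countably many copies of $K$ carried by a group can be redistributed equivariantly so that each of its circles receives one copy of $K^{\mathbb{N}}$. Hence $K^{\mathbb{Z}\times\mathbb{N}}$ is a complement. We do not know whether the theorem holds for every $Y$ of zero type.

\section{Counterexamples to Pinsker's conjecture}

From now on $Y$ is a free ergodic system, with no assumption on its powers. Either $\nu$ is a probability and $A=Y$, or $\nu$ is infinite and $A$ has finite positive measure. Fix the law $\rho$ of a $K$-process on a finite alphabet $L$ which is not Bernoulli \cite{OrnK,Kal}.

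Let $S$ be an aperiodic automorphism of $A$ with $Sy\in Gy$. We call its orbits \emph{threads}. Let $X_{S}$ be the space of pairs $(y,M)$, where $M:Gy\cap A\to L$ gives a \emph{mark} to each point, with the action $g(y,M)=(gy,M)$. Through $g\mapsto gy$ it is a Borel subset of $Y\times(L\cup\{*\})^{G}$. It becomes an extension of $Y$ when $\mu_{y}$ places independent copies of $\rho$ along the threads in $Gy$. We write $\widehat{X}\to\widehat{Y}$ for $X_{S}\to Y$ in the finite case, and for $X_{S}^{*}\to Y^{*}$ in the infinite case.

\begin{prop}\label{pro:pinsker}
If $\widehat{Y}$ has zero entropy, it is the Pinsker factor of $\widehat{X}$. Moreover, $\widehat{X}$ has finite positive entropy and $X_{S}$ is ergodic.
\end{prop}

\begin{proof}
View $z\in\widehat{Y}$ as a subset of $Y$, reduced to one point in the finite case. The sets $gz\cap A$ are finite and disjoint, and we say that their points have \emph{site} $g$. Given $z$, a point of $\widehat{X}$ consists of independent copies of $\rho$ on the threads in $Gz$.

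Let $f$ be a function on $\widehat{X}$ with $q$ values and $\eta=H(f\mid\widehat{Y})>0$. By martingale convergence, there are an integer $r$ and a function $f_{0}$ with $q$ values such that
\[
H(f\mid f_{0})+H(f_{0}\mid f)<\eta/4
\]
and such that, given $z$, $f_{0}$ depends only on the marks of a set $I(z)$ made of at most $r$ intervals of length at most $r$, lying on distinct threads. As $\rho$ has trivial tail, there is $d$ such that $r$ consecutive marks have mutual information less than $\eta/8r$ with all the marks more than $d$ steps before them. Choose a finite $D\subset G$ such that, with probability at least $1-\eta/(8\log q)$, all points within $d$ steps of $I(z)$ have their site in $D$. Call $z$ \emph{good} in that case.

Let $F\subset G$ be finite, with the sets $Dg$, $g\in F$, pairwise disjoint. Fix $z$ and consider the intervals of the sets $I(gz)$, for $g\in F$ with $gz$ good. Any two on the same thread are more than $d$ apart. By the chain rule, the total correlation of their marks is at most $|F|\eta/8$, and so is that of the corresponding variables $f_{0}\circ g$. Each remaining $g\in F$ adds at most $\log q$. Integrating in $z$ gives $\TC((f_{0}\circ g)_{g\in F}\mid\widehat{Y})\leq|F|\eta/4$, whence
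\[
H\bigl((f\circ g)_{g\in F}\bigr)\geq|F|\bigl(H(f_{0}\mid\widehat{Y})-\eta/4-H(f_{0}\mid f)\bigr)\geq|F|\eta/2.
\]
Each $F_{m}$ contains such a set $F$ with $|F|\geq|F_{m}|/|D|^{2}$. Thus the process of $f$ has positive entropy, and $\widehat{Y}$ is the Pinsker factor. The marks at site $e$ generate $\widehat{X}$ over $\widehat{Y}$, so the entropy of $\widehat{X}$ is at most $\nu(A)\log|L|$.

In the finite case, invariant sets belong to the Pinsker factor, so they are trivial. In the infinite case, let $E\subset X_{S}$ be invariant. Then $t=\mu_{y}(E)$ is constant; suppose that $0<t<1$. The particles in $E$ and in its complement project to independent Poisson processes $\omega_{1}$ and $\omega_{2}$ on $Y$. Each is determined by the other and by $\omega_{1}\cup\omega_{2}$, which has zero entropy. By independence, both have zero entropy. But they are not $Y^{*}$-measurable, a contradiction.
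\end{proof}

We shall choose $S$ so that its threads look like small random samples of the orbit. The reason is the following version of the pinning lemma of Montanari \cite{Mon} and Raghavendra and Tan \cite{RT}.

\begin{prop}\label{pro:pinning}
Let $\Xi_{1},\dots,\Xi_{N}$ be random variables with at most $e^{h}$ values each, and let $k,r\geq1$ be integers with $k^{2}\leq N$. There is a function $\Theta$ of these variables such that $H(\Theta)\leq rkh$ and such that the average of $\TC(\Xi_{i_{1}},\dots,\Xi_{i_{k}}\mid\Theta)$ over the $k$-tuples of distinct indices is at most $2kh/r$.
\end{prop}

\begin{proof}
Take independent uniform indices $t_{1},t_{2},\dots$, and let $a_{l}$ be the average of $H(\Xi_{t_{l+1}}\mid\Xi_{t_{1}},\dots,\Xi_{t_{l}})$ over these indices. This sequence is non-increasing and lies in $[0,h]$, so $a_{l}-a_{l+k}\leq h/r$ for some $l<rk$. With $\Theta=(\Xi_{t_{1}},\dots,\Xi_{t_{l}})$, the average of $\TC(\Xi_{t_{l+1}},\dots,\Xi_{t_{l+k}}\mid\Theta)$ equals $\sum_{0\leq j<k}(a_{l}-a_{l+j})\leq kh/r$. Fix $t_{1},\dots,t_{l}$ for which this bound persists. The next $k$ indices are distinct with probability at least $1/2$, and $\TC\geq0$.
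\end{proof}

We now construct $S$. Write $\rho_{n}$ for the law of $n$ consecutive marks. There is $\varepsilon_{0}>0$ such that, for every $n$, some $k\geq2$ satisfies
\begin{equation}\label{eq:far}
\dbar_{[1,nk]}(\rho_{nk},\alpha)\geq\varepsilon_{0}\quad\text{for every product measure }\alpha\text{ on }(L^{n})^{k}.
\end{equation}
Otherwise, by (\ref{eq:cut}), Proposition \ref{pro:cut} would apply to $\rho$ with randomly shifted partitions of $\mathbb{Z}$ into intervals, and $\rho$ would be Bernoulli.

At stage $s$, the set $A$ is measurably partitioned into finite sets, called \emph{$s$-cells}. Each lies in one orbit and is arranged as an array of $w_{s}$ rows of length $n_{s}$. We start with $w_{1}=n_{1}=1$. Given stage $s$, put $n=n_{s}$ and $c=w_{s}n_{s}$, choose $k$ as in (\ref{eq:far}), and take a multiple $N$ of $k$ with
\begin{equation}\label{eq:N}
N\geq s^{6}c^{2}k^{3}.
\end{equation}
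Gather the $s$-cells of each orbit into families of $N$ cells, numbered from $1$ to $N$. The unions of these families are the $(s+1)$-cells. To form them, use a Rokhlin tower of height $N$ for the map induced by $R$ on the first entries of the $s$-cells; the remainder is cut into $N$ sets of equal measure, which are matched within orbits by ergodicity. If $N$ is large and the remainder is small, $y$ and $Ry$ lie in the same $(s+1)$-cell outside a set of measure $2^{-s}$. We require this, so that the cells containing $y$ increase to $Gy\cap A$.

It remains to arrange the new cells as arrays. Let $C\subset A$ contain one point of each. For $y\in C$, let $g_{i,a}(y)$ be the element of $G$ which takes $y$ to the $a$-th entry of the $i$-th cell of its family, for $i\leq N$ and $a\leq c$. The function $\mathbf{g}=(g_{i,a})$ has countably many values and $\nu$ is continuous. We can therefore choose a permutation $\sigma(y)$ of $\{1,\dots,N\}$ which, under the normalized measure on $C$, is \emph{uniformly distributed and independent of $\mathbf{g}$}. Place the cells numbered $\sigma(1),\dots,\sigma(k)$ side by side to form a \emph{band}, place the next $k$ cells in a second band below it, and so on. Thus $n_{s+1}=kn_{s}$.

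Finally, let $Sy$ be the right neighbour of $y$ in its row, for $s$ large. As $n_{s}\to\infty$, this defines an aperiodic automorphism of $A$. It is fixed for the rest of the paper.

\begin{prop}\label{pro:noproduct}
Let $V\to Y$, $v\mapsto\bar{v}$, be an extension and let $(K,\kappa)$ be any probability system. There is no equivariant map $\chi:V\times K\to X_{S}$ such that $\chi(v,\cdot)$ has law $\mu_{\bar{v}}$ for almost every $v$.
\end{prop}

\begin{proof}
Suppose that $\chi$ exists. For $\bar{v}\in A$, let $M(v,u)$ be the mark of $\bar{v}$ in $\chi(v,u)$. By equivariance, the mark of $g\bar{v}\in A$ is $M(gv,gu)$. Fix $0<\varepsilon<\varepsilon_{0}$. There are a map $Q:K\to\{1,\dots,q\}$ and a function $M'(v,u)=\varphi(v,Q(u))$ which differs from $M$ on a proportion at most $\varepsilon$ of $\{\bar{v}\in A\}\times K$.

Consider the passage from stage $s$ to stage $s+1$, where $s\geq\log q$. Choose $v$ at random in $\{\bar{v}\in C\}$, and $u$ independently with law $\kappa$. Write $g_{i,a}=g_{i,a}(\bar{v})$. The entry $(i,a)$ has the true mark $M(g_{i,a}v,g_{i,a}u)$ and the approximate mark $M'(g_{i,a}v,g_{i,a}u)$. The maps $(v,u)\mapsto(g_{i,a}v,g_{i,a}u)$ are injective and measure preserving, and their images partition $\{\bar{v}\in A\}\times K$. So the mean proportion of entries at which the two marks differ is at most $\varepsilon$.

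Put $\Xi_{i}=(Q(g_{i,a}u))_{a\leq c}$. Given $v$, the approximate marks of cell $i$ are functions of $\Xi_{i}$, and the law of $(\Xi_{1},\dots,\Xi_{N})$ depends only on $\mathbf{g}(\bar{v})$. For each value of $\mathbf{g}$, take $\Theta$ from Proposition \ref{pro:pinning}, with $h=sc$ and $r=s^{3}ck$. Let $M_{j}$ and $M_{j}'$ be the arrays of true and approximate marks of band $j$, for $j\leq N/k$. Entropies below are computed with $v$ fixed.

Given $\mathbf{g}$, the indices of band $j$ form a uniform $k$-tuple of distinct indices. Hence the total correlation, given $\Theta$, of the $k$ cells of $M_{j}'$ is at most $2kh/r=2/s^{2}$ on average over $v$ and $j$.

On the other hand, distinct rows lie on distinct threads. Given $v$, the $M_{j}$ are therefore independent with law $\rho_{nk}^{\otimes w_{s}}$, and (\ref{eq:N}) gives
\[
\frac{k}{N}\sum_{j}I(M_{j};\Theta)\leq\frac{k}{N}H(\Theta)\leq\frac{s^{4}c^{2}k^{3}}{N}\leq\frac{1}{s^{2}}.
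\]

Now condition on $v$ and $\Theta$, and compare four laws on the arrays of band $j$: the law $\rho_{nk}^{\otimes w_{s}}$, the law of $M_{j}$, the law of $M_{j}'$, and the product of the $k$ cell marginals of $M_{j}'$. The distance $\dbar$ is at most the total variation distance, which Pinsker's inequality bounds by the square root of half the divergence. On average over $v$, $j$ and $\Theta$, the three successive distances are thus at most $1/s$, $\varepsilon$ and $1/s$. So $\rho_{nk}^{\otimes w_{s}}$ lies within $\varepsilon+2/s$ of some product over the $k$ cells. The same bound holds for the marginals on at least one row. For large $s$, this contradicts (\ref{eq:far}).
\end{proof}

\begin{thm}\label{thm:poisson}
Let $Y$ be a free ergodic system of infinite measure and zero Poisson entropy. Then $Y$ is the Poisson-Pinsker factor of an ergodic system $X$ of finite positive Poisson entropy such that $X^{*}$ is not a factor of any product $Z\times K$, with $Z$ ergodic of zero entropy and $K$ cpe. If $Y$ is of zero type, then $X^{*}$ is mixing.
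\end{thm}

\begin{proof}
Take $X=X_{S}$. It is of zero type if $Y$ is, and Proposition \ref{pro:pinsker} applies. Suppose that $\widehat{X}$ is a factor of $Z\times K$. By Section \ref{sub:entropy}, the resulting map to $\widehat{Y}$ is a function $z(\zeta)$ of $\zeta\in Z$ alone, and the conditional law on $\widehat{X}$ given $\zeta$ equals the conditional law given $z(\zeta)$. Let
\[
V=\{(\zeta,y):y\in z(\zeta)\},
\]
with the measure obtained by integrating the counting measure of $z(\zeta)$ over $Z$. Then $(\zeta,y)\mapsto y$ is an extension of $Y$. Let $\chi(\zeta,y,u)$ be the point above $y$ in the image of $(\zeta,u)$. The map $\chi$ is equivariant and $\chi(\zeta,y,\cdot)$ has law $\mu_{y}$. This contradicts Proposition \ref{pro:noproduct}.
\end{proof}

\begin{cor}\label{cor:ID}
Every countably infinite amenable group has a real-valued stationary infinitely divisible process, with all moments finite, whose dynamical system is free, mixing, of finite entropy, and not a factor of the product of an ergodic zero entropy system and a cpe system.
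\end{cor}

\begin{proof}
Danilenko \cite{Dan} constructs a free ergodic infinite system $Y$ of zero type whose suspension has zero entropy. Let $\pi:X\to Y$ be given by Theorem \ref{thm:poisson}. Choose an injection $\varphi$ of $\pi^{-1}A$ into a rationally independent Cantor subset of $[1,2]$, and set $\varphi=0$ elsewhere. The process $\bigl(\sum_{x\in\xi}\varphi(gx)\bigr)_{g\in G}$ on $X^{*}$ is infinitely divisible and has all moments. Its value at $g$ determines the finite set $g\xi\cap\pi^{-1}A$, so it generates $X^{*}$.
\end{proof}

In finite measure, the same construction also controls the cpe factors.

\begin{thm}\label{thm:finite}
Let $Y$ be a free ergodic probability system of zero entropy. Then $Y$ is the Pinsker factor of an ergodic system $X$ of finite positive entropy such that:
\begin{enumerate}
\item $X$ is not a factor of any product $Z\times K$, with $Z$ ergodic of zero entropy and $K$ cpe;
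\item every cpe factor of $X$ is a factor of a Bernoulli shift.
\end{enumerate}
\end{thm}

\begin{proof}
Take $X=X_{S}$. Proposition \ref{pro:pinsker} applies, and (1) is proved as in Theorem \ref{thm:poisson}, with $V=Z$.

For (2), regard the threads in $Gy$ as subsets of $G$, through $g\mapsto gy$. We first show that, for independent $y$ and $y'$, each thread of $y$ meets each thread of $y'$ in a finite set. Let $J_{s}(y)\subset G$ be the row containing $e$ at stage $s$, and fix $g\in G$. If $g\in J_{s+1}(y)\setminus J_{s}(y)$, then $y$ and $gy$ lie in two distinct $s$-cells of one band. The value of $\mathbf{g}$ for the family of $y$, together with the entry $(i,a)$ occupied by $y$, determines whether $gy$ is in that family, and in which cell. Given these data, $\sigma$ is uniform. The event therefore has probability at most $(k-1)/(N-1)\leq k/N$. Summing over $g\in J_{s+1}(y')$, we obtain
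\[
\mathbb{P}\bigl((J_{s+1}(y)\setminus J_{s}(y))\cap J_{s+1}(y')\neq\emptyset\bigr)\leq n_{s}k^{2}/N\leq s^{-6}.
\]
The same holds with $y$ and $y'$ exchanged. By the Borel-Cantelli lemma, the sequence $J_{s}(y)\cap J_{s}(y')$ is eventually constant. This proves the claim for the threads through $e$, and by invariance for all threads.

The $s$-cells are placed in each later cell as the blocks of a grid. Hence the $w_{s}$ threads crossing a given $s$-cell all cross the same $s$-cells, and their union is a union of $s$-cells. These unions form a partition $\mathcal{H}_{s}(y)$ of $G$. By the claim, $\mathcal{H}_{s}(y)\vee\mathcal{H}_{s}(y')$ has finite pieces.

Let $f$ be a finite-valued function on a cpe factor of $X$, and let $\lambda$ be the law of its process. The factor is independent of $Y$, so $\lambda$ is also the conditional law given $y$. For large $s$, $f$ agrees, with probability at least $1-\varepsilon$, with a function of $y$ and of the marks of its $s$-cell. Given $y$, the process of this function has independent restrictions to the pieces of $\mathcal{H}_{s}(y)$. By the two parts of (\ref{eq:cut}),
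\[
\dbar\bigl(\lambda,\lambda^{\mathcal{H}_{s}(y)}\bigr)\leq2\varepsilon\quad\text{and}\quad\dbar\bigl(\lambda^{\mathcal{H}_{s}(y)},\lambda^{\mathcal{H}_{s}(y)\vee\mathcal{H}_{s}(y')}\bigr)\leq\dbar\bigl(\lambda,\lambda^{\mathcal{H}_{s}(y')}\bigr)\leq2\varepsilon.
\]
Proposition \ref{pro:cut} shows that $\lambda$ is a factor of $B$. As $f$ is arbitrary, (2) follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFS} T. Adams, N. Friedman and C. E. Silva, Rank-one weak mixing for nonsingular transformations, \emph{Israel J. Math.} 102 (1997).

\bibitem{Aus} T. Austin, Measure concentration and the weak Pinsker property, \emph{Publ. Math. IH\'ES} 128 (2018), 1--119.

\bibitem{CFW} A. Connes, J. Feldman and B. Weiss, An amenable equivalence relation is generated by a single transformation, \emph{Ergodic Theory Dynam. Systems} 1 (1981).

\bibitem{Dan} A. I. Danilenko, Mixing actions of $0$-entropy for countable amenable groups, arXiv:1610.07285.

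\bibitem{DP} A. I. Danilenko and K. K. Park, Generators and Bernoullian factors for amenable actions and cocycles on their orbits, \emph{Ergodic Theory Dynam. Systems} 22 (2002).

\bibitem{dlR} T. de la Rue, Entropie d'un syst\`eme dynamique gaussien: cas d'une action de $\mathbb{Z}^{d}$, \emph{C. R. Acad. Sci. Paris} 317 (1993).

\bibitem{DGRS} A. H. Dooley, V. Ya. Golodets, D. J. Rudolph and S. D. Sinel'shchikov, Non-Bernoulli systems with completely positive entropy, \emph{Ergodic Theory Dynam. Systems} 28 (2008).

\bibitem{GTW} E. Glasner, J.-P. Thouvenot and B. Weiss, Entropy theory without a past, \emph{Ergodic Theory Dynam. Systems} 20 (2000).

\bibitem{JMRR} \'E. Janvresse, T. Meyerovitch, E. Roy and T. de la Rue, Poisson suspensions and entropy for infinite transformations, \emph{Trans. Amer. Math. Soc.} 362 (2010), 3069--3094.

\bibitem{Kal} S. Kalikow, $T,T^{-1}$ transformation is not loosely Bernoulli, \emph{Ann. of Math.} 115 (1982).

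\bibitem{Kie} J. C. Kieffer, A simple development of the Thouvenot relative isomorphism theory, \emph{Ann. Probab.} 12 (1984), 204--211.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2017.

\bibitem{Mey} T. Meyerovitch, Ergodicity of Poisson products and applications, \emph{Ann. Probab.} 41 (2013).

\bibitem{Mon} A. Montanari, Estimating random variables from random sparse observations, \emph{European Trans. Telecommun.} 19 (2008).

\bibitem{OrnK} D. S. Ornstein, An example of a Kolmogorov automorphism that is not a Bernoulli shift, \emph{Adv. Math.} 10 (1973).

\bibitem{OrnPin} D. S. Ornstein, A $K$ automorphism with no square root and Pinsker's conjecture; A mixing transformation for which Pinsker's conjecture fails, \emph{Adv. Math.} 10 (1973).

\bibitem{OW} D. S. Ornstein and B. Weiss, Entropy and isomorphism theorems for actions of amenable groups, \emph{J. Analyse Math.} 48 (1987).

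\bibitem{Pin} M. S. Pinsker, Dynamical systems with completely positive or zero entropy, \emph{Soviet Math. Dokl.} 1 (1960).

\bibitem{RT} P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, \emph{Proc. ACM-SIAM Symposium on Discrete Algorithms}, 2012.

\bibitem{Rah} M. Rahe, Relatively finitely determined implies relatively very weak Bernoulli, \emph{Canad. J. Math.} 30 (1978).

\bibitem{RoyInf} E. Roy, Poisson suspensions and infinite ergodic theory, \emph{Ergodic Theory Dynam. Systems} 29 (2009).

\bibitem{RoyPin} E. Roy, Poisson-Pinsker factor and infinite measure preserving group actions, \emph{Proc. Amer. Math. Soc.} 138 (2010); arXiv:0909.1425.

\bibitem{RW} D. J. Rudolph and B. Weiss, Entropy and mixing for amenable group actions, \emph{Ann. of Math.} 151 (2000).

\bibitem{Shi} P. C. Shields, Almost block independence, \emph{Z. Wahrsch. Verw. Gebiete} 49 (1979).

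\bibitem{Tho1} J.-P. Thouvenot, Quelques propri\'et\'es des syst\`emes dynamiques qui se d\'ecomposent en un produit de deux syst\`emes dont l'un est un sch\'ema de Bernoulli, \emph{Israel J. Math.} 21 (1975).

\bibitem{Tho2} J.-P. Thouvenot, Remarques sur les syst\`emes dynamiques donn\'es avec plusieurs facteurs, \emph{Israel J. Math.} 21 (1975).

\end{thebibliography}

\end{document}
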